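\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\aut}{\mathsf{aut}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Bin}{\mathrm{Binom}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\title{Random graph matching at Otter's threshold:\\ a phase transition in circuit depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two correlated \ER{} graphs $\cG(n,q)$ can be matched in polynomial time when their edge correlation satisfies $\rho^2>\alpha\approx0.338$, where $\alpha$ is Otter's constant. For sparse graphs the problem is conjectured to be hard when $\rho^2<\alpha$. We prove, with no complexity assumption, that $\alpha$ is the exact threshold for Boolean circuits of small depth. Let $nq=\Theta(\log n)$ be large enough for exact recovery to be statistically possible. Above the threshold, a circuit of polynomial size and depth $O(\log\log n)$ recovers the whole matching. Below it, a circuit of polynomial size needs depth $\Omega(\log n/(\log\log n)^2)$ to match more than $O(\sqrt n)$ vertices, even if it may depend arbitrarily on one of the two graphs. Improving this bound by a factor $\omega(\log\log n)$ would separate $\mathsf{NP}$ from $\mathsf{NC}^1$.

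The lower bound comes from showing that a shallow circuit is sensitive only to the low-degree part of a likelihood ratio, and that below the threshold this part stays bounded when one graph and one true pair are given.
\end{abstract}

\tableofcontents

\section{Introduction}

Graph matching asks for the hidden correspondence between the vertices of two noisy copies of a network. Its average-case complexity is usually studied in the following model \cite{PG11}.

\begin{definition}[Correlated \ER{} graph model]
Let $\pi$ be a uniformly random permutation of $[n]$, and let $0<q\le1/2$. Given $\pi$, the pairs $(A_{uv},B_{\pi(u)\pi(v)})$, $u<v$, are independent, and each consists of two Bernoulli$(q)$ variables with correlation coefficient $\rho$. We write $(A,B)\sim\cG(n,q,\rho)$ and $d=nq$.
\end{definition}

The number $t_k$ of unlabeled rooted trees with $k$ edges satisfies
\begin{equation}\label{eq:otter}
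t_k=\Theta(k^{-3/2}\alpha^{-k}),\qquad \alpha\approx0.338,
\end{equation}
by a theorem of Otter \cite{Ott48}. Mao, Wu, Xu and Yu \cite{MWXY23} showed that counting trees recovers $\pi$ in polynomial time when $\rho^2>\alpha$. For polylogarithmic degrees, near-quadratic time is now known to suffice \cite{CWY26}. When $d=n^{\Omega(1)}$ any constant correlation is enough \cite{DL23}, but for sparse graphs $\alpha$ is believed to be a real barrier. The basic case is $d=\lambda\log n$. Here exact recovery is statistically possible once $\lambda\rho>1$ \cite{CK17,WXY22}, and \cite{MWXY23} left open whether it can be done efficiently when
\begin{equation}\label{eq:gap}
1/\lambda<\rho<\sqrt\alpha .
\end{equation}

The existing evidence for hardness concerns particular kinds of statistics. Correlation tests on local trees fail below the threshold \cite{GMS24}, and so do low-degree polynomial tests \cite{DDL25,CDGL24}. Hardness of recovery follows if one assumes a version of the low-degree conjecture \cite{Hop18,Li25}, but standard forms of that conjecture are false in general \cite{BHJK25,Mao26}. We prove an unconditional lower bound for Boolean circuits with unbounded fan-in, together with an upper bound in the same model that places the transition exactly at $\alpha$.

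\begin{theorem*}
Fix $\rho\in(0,1]$ and $\lambda>1/\rho$, and let $d=\lambda\log n$.
\begin{itemize}
\item \emph{(Above the threshold)} If $\rho^2>\alpha$, a circuit of polynomial size and depth $O(\log\log n)$ recovers $\pi$ with high probability.
\item \emph{(Below the threshold)} If $\rho^2<\alpha$, there is $c>0$ such that every circuit of polynomial size and depth at most $c\log n/(\log\log n)^2$ matches only $O(\sqrt n)$ vertices correctly in expectation. At depth $O(\log\log n)$, doing better requires size $\exp(n^{\Omega(1/(\log\log n)^2)})$.
\end{itemize}
If instead $d$ is a sufficiently large constant, then the depth needed by polynomial-size circuits to match a constant fraction of the vertices is $O(\log\log n)$ for $\rho^2>\alpha$ and $\Omega(\log n/\log\log n)$ for $\rho^2<\alpha$.
\end{theorem*}

The required depth thus jumps almost exponentially at Otter's constant. The theorem does not exclude all polynomial-time algorithms in the region \eqref{eq:gap}, which would imply $\mathsf P\ne\mathsf{NP}$. Section~\ref{sec:model} explains how close the depth bound is to the limits of current complexity theory.

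\subsection{Key challenges and technical innovations}

The proof has three parts.
\begin{enumerate}
\item \emph{From polynomials to circuits.} A shallow circuit is close to a low-degree polynomial under a product measure \cite{LMN93,Tal17}. This says nothing directly about the correlated model, which is nearly singular with respect to the independent one. Braverman \cite{Bra10} constructed polynomials that dominate a circuit and are close to it in $L^1$. That suffices when low moments match exactly. Here even the edge counts of $A$ and $B$ are correlated, and we need closeness in $L^2$. This stronger form of sandwiching appears in learning theory \cite{KSV24}, where the lack of good bounds for circuits was bypassed in \cite{CKKSV24}. We obtain it by approximating circuits in $L^4$, using the decay of the noise semigroup on tail spaces, an idea of Mendel and Naor \cite{MN14}.

\item \emph{Dense subgraphs.} The low-degree norm of the likelihood ratio is a sum of $\rho^{2e(H)}$ over unlabeled graphs $H$ \cite{MWXY24}. It diverges because of dense graphs that almost never occur. Ding, Du and Li \cite{DDL25} remove them by conditioning, which reaches degree $\exp(o(\frac{\log n}{\log d}\wedge\sqrt{\log n}))$. We instead fix $A$ and bound dense components in $L^1$ and sparse components in $L^2$. This reaches degree $n^{c/\log d}$ and leaves the dependence on $A$ unrestricted. As in \cite{Li25}, conditioning on one true pair takes us from detection to recovery.

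\item \emph{A shallow algorithm.} The chandeliers of \cite{MWXY23} have $\Theta(\log n)$ edges, and their counts involve the whole graph. We count trees with only $O(\log d)$ edges and then square the false-positive rate repeatedly. The resulting test has radius $O(\log\log n)$. It uses the orthogonal polynomials of \cite{GMS24} and the dangling-tree rule of \cite{GM20,GML24}, in the five-tree form of \cite{CWY26}.
\end{enumerate}

Average-case lower bounds for shallow circuits are known for cliques \cite{Ros08}, for random optimization \cite{GJW24}, and for problems with a sharp statistical threshold \cite{GMZ23}. Our transition lies strictly inside the statistically feasible region. Other rigorous consequences of low-degree bounds appear in \cite{HKK26,CL26}.

\subsection{Notation}

For a rooted graph $H$, let $e(H)$ be its number of edges and $\aut(H)$ its number of root-preserving automorphisms. For a rooted tree $T$, let $T_x$ be the subtree descending from $x$. The one-vertex tree is $\bullet$. A \emph{ball} is the subgraph induced by the vertices within a given distance of its center, rooted at the center.

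On $\{0,1\}^E$ with a product measure $\Q$, inner products and norms are taken under $\Q$. We write $f^{\le D}$ for the orthogonal projection of $f$ onto polynomials of degree at most $D$, and $f^{\ge k}=f-f^{\le k-1}$. Logarithms are natural unless a base is shown.

\subsection{Organization}

Section~\ref{sec:results} states the results. Section~\ref{sec:lower} derives the lower bound from a moment estimate, proved in Section~\ref{sec:moment}, and a theorem on circuits, proved in Section~\ref{sec:approx}. Section~\ref{sec:upper} constructs the matching circuit. Appendix~\ref{app} collects the standard facts that we use.

\section{Main results and discussions}\label{sec:results}

\subsection{Circuits and computational guarantees}

\begin{definition}[Circuit]
A circuit is a directed acyclic graph whose sources are input bits or constants and whose other nodes are AND and OR gates of unbounded fan-in. Any wire may be negated. The \emph{size} is the number of nodes, and the \emph{depth} is the length of a longest path.

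A \emph{matching circuit} has outputs $(f_{uv})_{u,v\in[n]}$ and assigns to $u$ the list of candidates $\{v:f_{uv}=1\}$. It has \emph{list size} $\ell\ge1$ if no list ever has more than $\ell$ elements. The case $\ell=1$ describes a partial map $\hat\pi$.
\end{definition}

\begin{theorem}[Below the threshold]\label{thm:lower}
For every $\epsilon>0$ there are $c,C>0$ such that the following holds for large $n$. Suppose that $S\ge n$, $h\ge1$, and
\begin{equation}\label{eq:cond}
\rho^2\le\alpha-\epsilon,\qquad d\ge2,\qquad h\log\log S\le \frac{c\log n}{\log d}.
\end{equation}
For every graph $A$, choose any circuit of size at most $S$ and depth at most $h$, and run it on input $B$.
\begin{itemize}
\item \emph{(Recovery)} If these are matching circuits with list size $\ell$, then for every $u$,
\[
\Pr\{f_{u\pi(u)}=1\}\le C\sqrt{\ell/n}.
\]
\item \emph{(Detection)} If they have a single output, which equals $1$ with probability $y$ when $A$ and $B$ are independent $\cG(n,q)$ graphs, then it equals $1$ with probability at most $C(y+1/n)^{1/4}$ under $\cG(n,q,\rho)$.
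\end{itemize}
Both conclusions also hold, with absolute constants and for every $q\le1/2$, if \eqref{eq:cond} is replaced by $h\log\log S\le c\log(1/|\rho|)$.
\end{theorem}

A circuit on input $(A,B)$ is a special case. Taking $\ell=1$ gives $O(\sqrt n)$ correct matches in expectation. Taking $\ell=o(n)$ shows that the circuit cannot even confine $\pi(u)$ to a vanishing fraction of the vertices. Randomized circuits obey the same bounds by averaging.

\begin{theorem}[Above the threshold]\label{thm:upper}
For every $\epsilon>0$ there is $d_0$ such that the following holds. Suppose that $\rho\ge\sqrt{\alpha+\epsilon}$ and $d_0\le d\le(\log n)^a$ for a constant $a$. There is a circuit of size $n^{O(1)}$ and depth $O(\log\log n)$ that outputs a map $\hat\pi:I\to[n]$, $I\subset[n]$, with $\hat\pi=\pi|_I$ with probability $1-o(1)$ and
\[
\E|I|\ge(1-4e^{-d/8}-o(1))n .
\]
If also $nq(q+\rho(1-q))\ge(1+\epsilon)\log n$, then $\hat\pi=\pi$ with probability $1-o(1)$. The implied constants depend only on $\epsilon$ and $a$.
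\end{theorem}

These two results give the theorem in the introduction. The link between circuits and polynomials is the following statement, in which the alternative $\P$ is arbitrary. It needs no symmetry and no noise.

\begin{theorem}[Circuits and the low-degree likelihood ratio]\label{thm:transfer}
There is an absolute constant $C$ with the following property. Let $\Q$ be the product Bernoulli$(q)$ measure on $\{0,1\}^E$, $0<q\le1/2$. Let $\P$ be any probability measure on $\{0,1\}^E$, and put $L=d\P/d\Q$. If $f$ has a circuit of size $S\ge2$ and depth $h\ge1$, if $0<\eta\le1$, and if $D\ge(C\log(S/\eta))^{20h}$, then
\[
\bigl|\P(f=1)-\langle L^{\le D},f\rangle\bigr|\le\eta\,\|L^{\le D}\|_2 .
\]
In particular,
\begin{equation}\label{eq:transfer}
\P(f=1)\le\|L^{\le D}\|_2\bigl(\sqrt{\Q(f=1)}+\eta\bigr).
\end{equation}
\end{theorem}

\subsection{On the choice of the circuit model}\label{sec:model}

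A lower bound for a restricted model is informative when the model can solve the problem where it is easy. The circuits of Theorem~\ref{thm:upper} lie well within the size and depth range of Theorem~\ref{thm:lower}. For polylogarithmic degrees they reach the conditions of \cite{MWXY23} for exact recovery.

Circuit depth is also a standard measure of parallel time, since it corresponds to time on a concurrent-read concurrent-write machine with polynomially many processors \cite{SV84}. The circuits need not be local, symmetric in the vertex labels, or efficiently constructible.

\begin{remark}[Comparison to the limits of circuit lower bounds]
In the region \eqref{eq:gap}, with high probability $\pi$ is the unique permutation maximizing the number of common edges \cite{CK17,WXY22}. Whether some permutation sends $u$ to $v$ and has at least $t$ common edges is an $\mathsf{NP}$ question. If $\mathsf{NP}$ had polynomial-size formulas, then so would each bit of the maximizer. Such formulas convert to polynomial-size circuits of depth $O(\log n/\log\log n)$, by the layering argument in Lemma~\ref{lem:facts}(b). A depth lower bound of $\omega(\log n/\log\log n)$ would therefore prove that $\mathsf{NP}$ is not contained in nonuniform $\mathsf{NC}^1$. Our bound is within a factor $O(\log\log n)$ of that scale.
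\end{remark}

\section{Analysis of circuits below the threshold}\label{sec:lower}

Let $\Q$ be the law of $\cG(n,q)$. Put $\bar A=(A-q)/\sqrt{q(1-q)}$ and $\bar A_F=\prod_{e\in E(F)}\bar A_e$, and define $\bar B_F$ similarly. Let $\mathcal R_D$ be the set of unlabeled rooted graphs with at most $D$ edges and at most $n$ vertices, in which only the root may be isolated. For $H\in\mathcal R_D$, let $N_H$ be the number of copies $F$ of $H$ in the complete graph that are rooted at $u$. Define
\[
W_{u,H}=\sum_{F}\bar A_F,\qquad
Z_u=\Bigl(\sum_{H\in\mathcal R_D}\rho^{2e(H)}\,\frac{W_{u,H}^2}{N_H}\Bigr)^{1/2},
\]
where the first sum runs over these copies.

\begin{proposition}\label{prop:norm}
Let $L$ be the density with respect to $\Q$ of the law of $B$ given $A$ and $\pi(u)=v$. Then $\|L^{\le D}\|_2=Z_u$ for every $v$.
\end{proposition}

\begin{proof}
The functions $\bar B_F$, indexed by edge sets $F$, form an orthonormal basis. Given $A$ and $\pi$, the entries of $B$ are independent and $\E[\bar B_{\pi(e)}\mid A,\pi]=\rho\bar A_e$. Root $F$ at $v$, adding $v$ as an isolated vertex if necessary, and let $H$ be its isomorphism class. Given $\pi(u)=v$, the graph $\pi^{-1}(F)$ is a uniform copy of $H$ rooted at $u$, independent of $A$. Hence $\langle L,\bar B_F\rangle=\rho^{e(H)}W_{u,H}/N_H$. Each class $H$ contains $N_H$ edge sets, so summing squares gives the claim.
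\end{proof}

\begin{proposition}\label{prop:moment}
Let $n$ be large.
\begin{enumerate}
\item[(a)] If $\rho^2\le\alpha-\epsilon$, $d\ge2$ and $\log(D+1)\le\epsilon\log n/(80\log d)$, then $\E Z_u\le C(\epsilon)$.
\item[(b)] If $18D\rho^2\le1$, then $\E Z_u\le\sqrt2$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:lower}}

Take $\eta=n^{-1/2}$, and let $D$ be the least integer allowed by Theorem~\ref{thm:transfer}. Since $S\ge n$, we have $\log(18D)=O(h\log\log S)$. For small $c$, each of the two hypotheses of the theorem therefore implies the corresponding hypothesis of Proposition~\ref{prop:moment}. So $\E Z_u$ is bounded by a constant $C'$.

For recovery, fix $A$, and hence the circuit. Apply \eqref{eq:transfer} to $f_{uv}$ and the law in Proposition~\ref{prop:norm}. Since $\sum_vf_{uv}\le\ell$ on every input, the Cauchy--Schwarz inequality gives
\[
\Pr\{f_{u\pi(u)}=1\mid A\}\le\frac{Z_u}{n}\sum_v\Bigl(\sqrt{\Q(f_{uv}=1)}+n^{-1/2}\Bigr)\le2Z_u\sqrt{\ell/n}.
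\]
Taking expectations proves the first bound.

For detection, let $f$ be the circuit chosen for $A$ and put $y(A)=\Q(f=1)$, so that $\E y(A)=y$. Applying \eqref{eq:transfer} and averaging over $\pi(1)$ gives $\Pr\{f=1\mid A\}\le Z_1(\sqrt{y(A)}+n^{-1/2})$. For every $z>0$ it follows that
\[
\Pr\{f=1\}\le\Pr\{Z_1>z\}+z(\sqrt y+n^{-1/2})\le C'/z+2z\sqrt{y+1/n}.
\]
Choose $z=(y+1/n)^{-1/4}$.\qed

\section{First moment calculation}\label{sec:moment}

We prove Proposition~\ref{prop:moment}. Part (b) is immediate from orthogonality, which gives $\E W_{u,H}^2=N_H$. A graph in $\mathcal R_D$ with $k\ge1$ edges has at most $2k+1$ vertices, so there are at most $\binom{k(2k+1)}{k}\le(9k)^k$ of them. Thus $\E Z_u^2\le\sum_{k\ge0}(9D\rho^2)^k\le2$. The rest of this section proves (a).

\subsection{Light and heavy components}

For a graph $H$, rooted or not, let $x(H)$ be its number of edges minus its number of non-root vertices. This quantity is additive over components. Put $\kappa=40\log d/\log n$. Call a connected graph $U$ \emph{heavy} if $x(U)>\kappa e(U)$, and \emph{light} otherwise. The hypothesis on $D$ gives
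\begin{equation}\label{eq:D}
(D+1)^{2\kappa}\le\exp(\epsilon),\qquad (D+1)^4\le n^{1/8}.
\end{equation}

\begin{lemma}\label{lem:sums}
Let $w(U)=(4d)^{e(U)/2}n^{-x(U)/2}$. Summing over unlabeled connected graphs $U$, rooted or not, with $1\le e(U)\le D$, we have
\[
\sum_{U\text{ light}}\rho^{2e(U)}\le C_1(\epsilon),\qquad \sum_{U\text{ heavy}}w(U)=O(n^{-1/4}).
\]
\end{lemma}

\begin{proof}
A connected graph with $k$ edges and $x(U)=x$ has $-1\le x\le k$. It consists of a spanning tree and at most $x+1$ further edges. By \eqref{eq:otter}, the number of such graphs is at most $C_0\alpha^{-k}(k+1)^{2x+2}$ for an absolute constant $C_0$.

For light graphs, use $x\le\kappa k$, the inequality $\rho^2/\alpha\le\exp(-2\epsilon)$, and \eqref{eq:D}. Their sum is at most $C_0\sum_k(k+2)^3\exp(-\epsilon k)<\infty$.

For heavy graphs we have $x\ge1$ and $n^{-x/8}\le d^{-5k}$. By \eqref{eq:D} and $1/\alpha<3$, their number is at most $C_03^kn^{x/8}$. Their sum is therefore at most
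\[
C_0\sum_{k\ge1}(6d^{-9/2})^k\sum_{x\ge1}n^{-x/4}=O(n^{-1/4}),
\]
because $d\ge2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:moment}(a)}

Write $H\in\mathcal R_D$ as $H'\sqcup H''$, where $H'$ is the union of its heavy components and $H''$ is the union of its light ones. Exactly one of the two parts contains the root, and an isolated root is light. A copy of $H$ rooted at $u$ splits uniquely into a copy $F'$ of $H'$ and a vertex-disjoint copy $F''$ of $H''$. The part containing the root is rooted at $u$, and the other part avoids $u$. Consequently $N_H=N'N''$, where
\[
N'\le n^{e(H')-x(H')}
\]
counts the choices of $F'$, and $N''$ counts the choices of $F''$ given $F'$. By symmetry, $N''$ does not depend on $F'$.

For each $F'$, define a vector $V^{F'}$ indexed by the possible $H''$, with entries
\[
V^{F'}_{H''}=\rho^{e(H'')}(N'')^{-1/2}\sum_{F''}\bar A_{F''}.
\]
The quantity $Z_u$ is the Euclidean norm of the vector with entries $\rho^{e(H)}W_{u,H}/\sqrt{N_H}$. The triangle inequality gives
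\begin{equation}\label{eq:triangle}
Z_u\le\sum_{H'}(N')^{-1/2}\sum_{F'}|\bar A_{F'}|\,\|V^{F'}\| .
\end{equation}

The two factors $|\bar A_{F'}|$ and $\|V^{F'}\|$ involve disjoint sets of edges, so they are independent. The first has mean $(2\sqrt{q(1-q)})^{e(H')}\le(4q)^{e(H')/2}$. For the second, note that given $H'$, the graph $H''$ is determined by the multiset of its components that have an edge. Orthogonality and Lemma~\ref{lem:sums} give
\[
\E\|V^{F'}\|^2\le\sum_{H''}\rho^{2e(H'')}\le\prod_{U\text{ light}}(1-\rho^{2e(U)})^{-1}\le\exp(2C_1).
\]
Here and below, products run over the graphs in Lemma~\ref{lem:sums}. Taking expectations in \eqref{eq:triangle}, we conclude that
\[
\E Z_u\le\exp(C_1)\sum_{H'}\sqrt{N'}\,(4q)^{e(H')/2}
\le\exp(C_1)\prod_{U\text{ heavy}}(1-w(U))^{-1}\le2\exp(C_1)
\]
for large $n$.\qed

\section{Polynomial approximation of circuits}\label{sec:approx}

Theorem~\ref{thm:transfer} combines two approximations. The first is exact outside an error set that a circuit can recognize. It is due to Braverman \cite{Bra10}, building on \cite{ABFR94}, and we include its proof for completeness.

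\begin{lemma}\label{lem:prob}
Let $f$ have a circuit of size $S\ge2$ and depth $h$, let $\nu$ be any probability measure on its inputs, and let $0<\delta\le1/2$. For some $r=O(\log^2(S/\delta))$, there are a polynomial $g$ and a circuit $\cE$ of size $O(S^2r)$ and depth at most $h+4$ such that
\[
\deg g\le r^h,\qquad \|g\|_\infty\le(3S)^{2r^h},\qquad \nu(\cE=1)\le\delta,\qquad g=f\ \text{ on }\{\cE=0\}.
\]
\end{lemma}

The second strengthens the usual $L^2$ approximation of circuits to $L^4$.

\begin{lemma}\label{lem:L4}
Let $f$ have a circuit of size $S\ge2$ and depth $h$, and let $\Lambda=(C\log S)^h$ be as in Lemma~\ref{lem:tal}. For every integer $m\ge1$ there is a polynomial $\tilde f$ of degree $O(m^3\Lambda^2)$ with $\|f-\tilde f\|_4\le3\cdot2^{-m}$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:transfer}}

Put $\delta=\eta^2/16$ and $\nu=(\P+\Q)/2$. Apply Lemma~\ref{lem:prob} to $1-f$, obtaining $g$ and $\cE$. Then $\cE=1$ has probability at most $2\delta$ under both $\P$ and $\Q$. Apply Lemma~\ref{lem:L4} to $\cE$, with the least $m$ such that $3\cdot2^{-m}(3S)^{2r^h}\le\delta$. Following Braverman, define
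\[
p=\bigl(1-g(1-\tilde\cE)\bigr)^2 .
\]
Let $\Lambda_0=C\log(S/\eta)$ with $C$ large. We have $r\le\Lambda_0^2$ and $m\le\Lambda_0^{2h+1}$, and the parameter $\Lambda$ of the circuit $\cE$ is at most $\Lambda_0^{h+4}$. Hence $\deg p\le\Lambda_0^{8h+12}\le D$.

If $f=1$ and $\cE=0$, then $g=0$ and so $p=1$. Since $p\ge0$ everywhere, we obtain the pointwise inequality
\begin{equation}\label{eq:dominate}
f\le p+\cE .
\end{equation}
Next let $f'=\max(f,\cE)$, and note that $f'=1-g(1-\cE)$. Thus $p=(f'+\xi)^2$, where $\xi=g(\tilde\cE-\cE)$ satisfies $\|\xi\|_4\le\delta$. Because $f'$ is Boolean,
\begin{equation}\label{eq:L2}
\|p-f\|_2\le2\|\xi\|_2+\|\xi\|_4^2+\|f'-f\|_2\le3\delta+\sqrt{2\delta}.
\end{equation}
Now $\E_\P p=\langle L^{\le D},p\rangle$ and $\|L^{\le D}\|_2\ge1$. From \eqref{eq:dominate} and \eqref{eq:L2} we get
\[
\P(f=1)\le\langle L^{\le D},f\rangle+(5\delta+\sqrt{2\delta})\|L^{\le D}\|_2\le\langle L^{\le D},f\rangle+\eta\|L^{\le D}\|_2 .
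\]
The same bound for $1-f$ gives the reverse inequality, since $\langle L^{\le D},1\rangle=1$. Finally, \eqref{eq:transfer} follows from the Cauchy--Schwarz inequality.\qed

\subsection{Proof of Lemma \ref{lem:prob}}

By De Morgan's laws we may assume that every gate is an OR, with at most $S$ incoming wires. For each gate and each $0\le j\le\lceil\log_2S\rceil$, draw $r_0=\lceil6\log(S/\delta)\rceil$ independent subsets of its wires, keeping each wire with probability $2^{-j}$. Let $r\ge2$ be the total number of subsets per gate.

Suppose that $b\ge1$ wires carry a $1$, and choose $j$ with $2^{j-1}<b\le2^j$. A subset at level $j$ contains exactly one of these wires with probability $b2^{-j}(1-2^{-j})^{b-1}>1/6$. Let $\cE=1$ if some gate receives a $1$ but none of its subsets contains exactly one $1$. For every input, this has probability at most $S(5/6)^{r_0}\le\delta$. We may thus fix the subsets so that $\nu(\cE=1)\le\delta$. Given the original circuit, $\cE$ can be computed with four more layers and $O(S^2r)$ gates.

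Replace each negation by $y\mapsto1-y$. Replace each gate with subsets $Y_1,\dots,Y_r$ by the polynomial $1-\prod_{j=1}^r(1-\sum_{i\in Y_j}y_i)$. The result $g$ has degree at most $r^h$ and equals $f$ when $\cE=0$. If $|y_i|$ and $|1-y_i|$ are at most $M\ge1$ on all incoming wires, the corresponding bound for the output is $(3SM)^r$. Induction on the depth gives $\|g\|_\infty\le(3S)^{2r^h}$.\qed

\subsection{Proof of Lemma \ref{lem:L4}}

For $z\in\mathbb C$, let $P_z$ multiply the degree-$j$ part of the orthogonal expansion under $\Q$ by $e^{-jz}$. For real $t\ge0$, $P_t$ averages over resampling each coordinate with probability $1-e^{-t}$, so it is a contraction on $L^\infty$. For $\operatorname{Re}z\ge0$, $P_z$ is a contraction on $L^2$.

We need two auxiliary results. The first transfers the Fourier tail bound for circuits to biased bits.

\begin{lemma}\label{lem:biased}
In the setting of Lemma~\ref{lem:L4}, $\|f^{\ge2k}\|_2^2\le4e^{-k/\Lambda}$ for every integer $k\ge1$.
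\end{lemma}

The second is a version of the tail-space estimate of \cite{MN14}.

\begin{lemma}\label{lem:smooth}
If $\|g\|_4\le1$, $0<t\le1$ and $k\ge1$ is an integer, then $P_tg$ is within $L^4$ distance $e^{-kt^2/25}$ of a polynomial of degree less than $k$.
\end{lemma}

Take $k=2\lceil6m\Lambda\rceil$ and $t=1/(8k)$. Lemma~\ref{lem:biased} gives $\|f^{\ge k}\|_2\le8^{-m}$. The operator $(I-P_t)^m$ multiplies the degree-$j$ part by a number between $0$ and $\min\{1,(tj)^m\}$. Therefore $\psi=(I-P_t)^mf$ satisfies $\|\psi\|_2\le2\cdot8^{-m}$. It also satisfies $\|\psi\|_\infty\le2^m$, so
\[
\|\psi\|_4\le\sqrt{\|\psi\|_2\|\psi\|_\infty}\le\sqrt2\cdot2^{-m}.
\]
On the other hand,
\[
f-\psi=\sum_{j=1}^m(-1)^{j+1}\binom mjP_t\bigl(P_{(j-1)t}f\bigr).
\]
Approximate each term by Lemma~\ref{lem:smooth}, with degree $50m/t^2=O(m^3\Lambda^2)$. The total error is at most $2^me^{-2m}\le2^{-m}$, which proves Lemma~\ref{lem:L4}.\qed

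\begin{proof}[Proof of Lemma~\ref{lem:biased}]
Write $x_i=\omega_iy_i$, with independent $\omega_i\sim\mathrm{Bernoulli}(2q)$ and uniform bits $y_i$. With $\sigma^2=q(1-q)$,
\[
\frac{x_i-q}{\sigma}=a_i+b_i,\qquad a_i=\frac{\omega_i/2-q}{\sigma},\qquad b_i=\frac{\omega_i(2y_i-1)}{2\sigma}.
\]
The functions $1,a_i,b_i$ are orthogonal, with $\E b_i^2=\vartheta:=1/(2(1-q))\ge1/2$ and $\E a_i^2=1-\vartheta$. Let $\hat f(U)$ denote the Fourier coefficients of $f$ under $\Q$. Substitute $a_i+b_i$ into the Fourier expansion. The terms with at least $k$ factors $b_i$ form the part of degree at least $k$ in $y$, and their total squared norm is
\[
\sum_U\hat f(U)^2\Pr\{\Bin(|U|,\vartheta)\ge k\}\ge\tfrac12\|f^{\ge2k}\|_2^2 .
\]
For each fixed $\omega$, the function of $y$ is a restriction of the circuit. By Lemma~\ref{lem:tal}, the left side is at most $2e^{-k/\Lambda}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
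We first show that $P_z$ is a contraction on $L^4$ in the sector $|\operatorname{Im}z|\le\operatorname{Re}z$. Write such a point as $z=\tau e^{i\varphi/2}$, with $\tau\ge0$ and $|\varphi|$ at most a right angle. The operators $P_{\tau\exp(i\varphi w)}$ form a bounded analytic family on the strip $0\le\operatorname{Re}w\le1$. They are $L^\infty$ contractions for $\operatorname{Re}w=0$ and $L^2$ contractions for $\operatorname{Re}w=1$. Stein's interpolation theorem \cite{Ste56} shows that the operator at $w=1/2$ is an $L^4$ contraction.

By duality, the distance to be bounded is the maximum of $\langle P_tg,u\rangle$ over functions $u$ with $\|u\|_{4/3}\le1$ that are orthogonal to all polynomials of degree less than $k$. Fix such a $u$ and put
\[
F(z)=\E_\Q[u\,P_zg]=\sum_{j\ge k}c_je^{-jz}.
\]
Then $|F|\le1$ in the sector. The part of the line $\operatorname{Re}z=4$ inside the sector contains a full period of $F$, so $|F|\le1$ on the whole line. The maximum principle for the polynomial $\sum_jc_j\zeta^{j-k}$ on $|\zeta|\le e^{-4}$ now gives $|F|\le e^{-k}$ on the line $\operatorname{Re}z=5$.

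Consider $F(z)e^{kz^2/25}$ on the triangle with vertices $0$ and $5\pm5i$. On the slanted sides $\operatorname{Re}z^2=0$, and on the vertical side $\operatorname{Re}z^2\le25$. The function is thus bounded by $1$ on the boundary, and hence inside. Evaluating at $z=t$ finishes the proof.
\end{proof}

\section{Shallow circuits above the threshold}\label{sec:upper}

In this section, $s=q+\rho(1-q)\ge\rho>1/2$ is the probability that an edge of $A$ is also present in $B$. We round $d$ up to a multiple of $1/n$, so that $nq\le d\le nq+1/n$ and $nd$ is an integer.

\subsection{A tree correlation test}

Under $\P_0$, let $T$ and $T'$ be independent Galton--Watson trees with offspring law $\Poi(d)$. Under $\P_1$, their roots have $\Poi(sd)$ shared children, each carrying an independent pair with law $\P_1$. Each root also has an independent $\Poi((1-s)d)$ number of private children, which carry independent $\Poi(d)$ Galton--Watson trees. The marginal laws are the same under $\P_0$ and $\P_1$.

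Put $\phi_\bullet=1$. If the children of the root of a tree $H$ carry the subtrees $H_1,\dots,H_k$, define
\begin{equation}\label{eq:phi}
\phi_H(T)=\sum_{Y\subset\{i:H_i=\bullet\}}(-d)^{|Y|}\sum_{(x_i)_{i\notin Y}}\ \prod_{i\notin Y}\phi_{H_i}(T_{x_i}),
\qquad f_H=\frac{\phi_H}{\sqrt{d^{e(H)}\aut(H)}},
\end{equation}
where the $x_i$ are distinct children of the root of $T$. These are local versions of signed tree counts; see \cite{GMS24} for the corresponding diagonalization of the likelihood ratio.

\begin{lemma}\label{lem:poly}
The functions $f_H$ are orthonormal, and $\E_1[f_H(T)f_{H'}(T')]=s^{e(H)}\mathbf 1_{\{H\cong H'\}}$. If $p$ is even, $d\ge1$, and every vertex of $H$ has at most $b$ children, then $\|f_H\|_p\le(pb)^{e(H)}$.
\end{lemma}

We use a family of trees with bounded degrees. By \eqref{eq:otter}, we can fix $K\ge1$, depending only on $\epsilon$, with $t_K(\alpha+\epsilon)^{K+1}\ge2$. Next fix an even $p\ge4$ so large that
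\[
\frac{24}{p}(K+1)\log_2\bigl(2p(K+1)\bigr)\le\frac17 .
\]
Set
\[
M=4\lceil(6/p)\log_2d\rceil,\qquad \theta=2^{M/4}\ge d^{6/p},\qquad N=K+M(K+1).
\]
Start with a path of $K$ edges rooted at one end. Repeat the following step $M$ times: take any rooted tree with $K$ edges, and attach the current tree to its root as an extra child subtree. The extra subtree is the only one with more than $K$ vertices, so distinct choices give distinct trees. We obtain a family $\cH$ of $m=t_K^M\le4^N$ trees with $N$ edges, in which each vertex has at most $K+1$ children. For $d\ge d_0(\epsilon)$, Lemma~\ref{lem:poly} and the choices of $K$ and $p$ give
\begin{equation}\label{eq:family}
ms^{2N+2}\ge\rho^{2K+2}\theta^4,\qquad
\sqrt m\,\max_{H\in\cH}\|f_H\|_p\le(2p(K+1))^N\le d^{1/6}.
\end{equation}

Define $X\in\mathbb R^{\cH}$ by $X_H=d^{-1/2}\sum_xf_H(T_x)$, summing over the children of the root. Define $X'$ from $T'$ in the same way. The first test is
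\[
\chi_0(T,T')=\mathbf 1\{\langle X,X'\rangle>\theta\|X'\|\}.
\]
Let $\chi_{j+1}(T,T')=1$ if the roots have children $x_1\ne x_2$ in $T$ and $y_1\ne y_2$ in $T'$ with $\chi_j(T_{x_i},T'_{y_i})=1$ for $i=1,2$. Put $J=\lceil\log_2(6\log n)\rceil$. The test $\chi_J$ depends only on the trees up to depth
\[
R=N+1+J=O(\log\log n).
\]

\begin{proposition}\label{prop:test}
For $d\ge d_0(\epsilon)$, we have $\P_0(\chi_J=1)\le n^{-6}$ and $\P_1(\chi_J=0)\le e^{-d/8}$.
\end{proposition}

\begin{algorithm}
\caption{Graph matching by shallow tree tests}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input:} graphs $A$ and $B$.
\State For $x\ne u$, let $T^A_{u,x}$ be the ball of radius $R$ around $x$ in $A-u$. Define $T^B_{v,y}$ similarly.
\State Call $(x,y)$ a \emph{witness} for $(u,v)$ if $A_{ux}=B_{vy}=1$, both $T^A_{u,x}$ and $T^B_{v,y}$ are trees, and $\chi_J(T^A_{u,x},T^B_{v,y})=1$.
\State Accept $(u,v)$ if it has five witnesses with distinct $x$'s and distinct $y$'s.
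\State \textbf{Output:} for each $u$, the least $v$ such that $(u,v)$ is accepted, if there is one.
\end{algorithmic}
\end{algorithm}

\subsection{Proof of Theorem \ref{thm:upper}}

We analyze Algorithm~\ref{alg} and then implement it as a circuit. We may take $\pi=\mathrm{id}$ in the analysis. Let $G=A\cup B$, an \ER{} graph with edge probability at most $2q$. We claim that each of the following events has probability $1-o(1)$.
\begin{itemize}
\item[$\cA_1$:] The maximum degree of $G$ is at most $\Delta=\lceil20(d+\log n)\rceil$.
\item[$\cA_2$:] No connected subgraph of $G$ with at most $6R+6$ edges has more edges than vertices.
\item[$\cA_3$:] There is no $(u,x,v,y)$ for which $T^A_{u,x}$ and $T^B_{v,y}$ are vertex-disjoint trees that avoid $\{u,v\}$, have at most $n^{1/4}$ vertices each, and pass the test $\chi_J$.
\end{itemize}
The Chernoff bound handles $\cA_1$. On this event every ball of radius $R$ has $n^{o(1)}$ vertices. For $\cA_2$, count spanning trees with two extra edges. Their expected number is at most $\sum_{k\le6R+6}\binom nkk^{k+2}(2q)^{k+1}=n^{-1+o(1)}$.

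For $\cA_3$, fix $(u,x,v,y)$ and unlabeled rooted trees $t,t'$ of depth at most $R$. Suppose that they have $k,k'\le n^{1/4}$ vertices, of which $k_0,k_0'$ lie at depth less than $R$. There are at most $n^{k+k'-2}/(\aut(t)\aut(t'))$ disjoint placements with roots $x$ and $y$ that avoid $\{u,v\}$.

For a given placement to be the pair of balls, its edges must be present in the respective graphs. Also, its vertices at depth less than $R$ must have no edge in the respective graph to the at least $n-3n^{1/4}$ vertices outside the two trees and $\{u,v\}$. These requirements concern distinct pairs of vertices, so they are independent. The total probability over all placements is therefore at most
\[
(1+o(1))\,\frac{d^{k-1}e^{-dk_0}}{\aut(t)}\cdot\frac{d^{k'-1}e^{-dk_0'}}{\aut(t')},
\]
uniformly in $t$ and $t'$. Apart from the factor $1+o(1)$, this is the $\P_0$-probability that the depth-$R$ truncations are $t$ and $t'$. Proposition~\ref{prop:test} and a union bound give $\Pr(\cA_3^c)=O(n^4\cdot n^{-6})$.

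\paragraph{Fake pairs.}
Assume $\cA_1\cap\cA_2\cap\cA_3$, and let $(x,y)$ be a witness for a pair $u\ne v$. If $u\in T^B_{v,y}$, then $y$ is joined to $u$ in $G-v$ by a path of length at most $R$. Otherwise $\cA_3$ shows that $v\in T^A_{u,x}$ or that the two balls meet. In either of these cases, $x$ is joined to $v$ in $G-u$ by a walk of length at most $2R+1$.

Among five witnesses, three fall under the same one of these two conclusions. Say that three distinct neighbors of $u$ are joined to $v$ in $G-u$; the other case is symmetric. The union of the three walks is connected. Adding $u$ and its three edges produces a connected subgraph with at most $6R+6$ edges and more edges than vertices. This contradicts $\cA_2$, so no fake pair is accepted.

\paragraph{True pairs.}
Let $\Gamma_u$ be the set of $x\ne u$ such that $T^A_{u,x}$ and $T^B_{u,x}$ are trees that pass $\chi_J$. Define $\Gamma$ in the same way without deleting a vertex.

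The two balls around a fixed $x$ can be coupled to the depth-$R$ truncation of $\P_1$ with error $o(1)$. To see this, explore the ball in $G$ breadth first, recording whether each edge lies in $A$, in $B$, or in both. With probability $1-o(1)$, at most $n^{1/4}$ vertices are explored. At each step, the three offspring counts are within total variation distance $O(d^2n^{-3/4})$ of independent Poisson variables with the required means. The probability of an additional edge inside the ball is $O(dn^{-1/2})$. The total error is $o(1)$. By Proposition~\ref{prop:test}, a fixed $x\neq u$ thus fails to belong to $\Gamma_u$, or to $\Gamma$, with probability at most $e^{-d/8}+o(1)$.

If $x\in\Gamma_u$ and $A_{ux}=B_{ux}=1$, then $(x,x)$ is a witness for $(u,u)$. The set $\Gamma_u$ is independent of the edges at $u$. Given $\Gamma_u$, the number of these witnesses is therefore $\Bin(|\Gamma_u|,sq)$. For large $d$, Markov's inequality and the Chernoff bound give
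\[
\Pr\{(u,u)\text{ is not accepted}\}\le\Pr\{|\Gamma_u|<n/2\}+\Pr\{\Bin(\lceil n/2\rceil,sq)\le4\}\le4e^{-d/8}+o(1).
\]
This proves the bound on $\E|I|$.

Now suppose that $nqs\ge(1+\epsilon)\log n$. Then $|\Gamma|=n-o(n)$ with high probability. Every vertex of $\Gamma$ at distance more than $R$ from $u$ in $G$ belongs to $\Gamma_u$. So with high probability, $|\Gamma_u|\ge(1-\epsilon/3)n$ for all $u$ simultaneously. Since $\epsilon<1$, we have $(1-\epsilon/3)(1+\epsilon)\ge1+\epsilon/3$. The probability that some true pair is not accepted is therefore at most
\[
o(1)+n\Pr\{\Bin(\lceil(1-\epsilon/3)n\rceil,sq)\le4\}\le o(1)+n^{-\epsilon/3+o(1)}=o(1).
\]

\paragraph{Size and depth.}
The circuit only needs to agree with the algorithm on $\cA_1$. By Lemma~\ref{lem:facts}(a), the first $\Delta$ neighbors of every vertex can be listed in constant depth. Reading a string stored at the $i$-th neighbor of a vertex is then an OR of ANDs. The following steps run in parallel for all $(u,x,v,y)$.
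\begin{enumerate}
\item Compute distances up to $R$ from $x$ in $A-u$ and from $y$ in $B-v$, using $R$ Boolean matrix products. A ball is a tree exactly when none of its edges joins vertices equidistant from the center and none of its vertices has two neighbors closer to the center. This is checked in constant depth. The children of a vertex are its neighbors in the ball that are one step farther away.
\item At the vertices of the balls, compute $n^{e(H)}\phi_H$ for all descendant subtrees $H$ of members of $\cH$, in order of height. This takes $N$ rounds. Each value is an integer with $O(N\log n)$ bits. By \eqref{eq:phi}, it is a sum of $(\log n)^{O(1)}$ products of boundedly many earlier values and fixed integers.
\item Evaluate $\chi_0$ on all pairs of vertices from the two balls that have depth at most $J$. Both $\langle X,X'\rangle$ and $\|X'\|^2$ are sums of $(\log n)^{O(1)}$ products of two values from step 2, with fixed rational weights. After clearing denominators, the conditions $\langle X,X'\rangle>0$ and $\langle X,X'\rangle^2>\theta^2\|X'\|^2$ compare integers with $(\log n)^{O(1)}$ bits.
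\item Evaluate $\chi_1,\dots,\chi_J$ in $J$ rounds, each using an OR over at most $\Delta^4$ choices of children.
\end{enumerate}
Iterated addition, multiplication of two integers, and comparison have formulas of size polynomial in their input length \cite{Vol99}. By Lemma~\ref{lem:facts}(b), every round in steps 2 and 3 has constant depth and polynomial size. So do the five-witness rule and the choice of the least accepted $v$. The total depth is $O(R)=O(\log\log n)$.\qed

\subsection{Proof of Lemma \ref{lem:poly}}

The subtrees at the children of the root form a Poisson process whose intensity is $d$ times the Galton--Watson law. We claim that $\phi_H$ is the multiple Poisson integral of $\phi_{H_1}\otimes\cdots\otimes\phi_{H_k}$, as defined in Lemma~\ref{lem:diagram}. This follows by induction. Such integrals have mean zero, so only the factors with $H_i=\bullet$ need to be centered, as in \eqref{eq:phi}. All moments are finite, because these functions are polynomials in subtree counts of bounded depth.

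Under $\P_1$, regard the shared and private children as a single marked Poisson process. Extend functions of one tree by zero on the private children of the other tree. By Lemma~\ref{lem:diagram},
\[
\E_1[\phi_H(T)\phi_{H'}(T')]=\sum_{\sigma}\prod_i\Bigl(sd\,\E_1[\phi_{H_i}(T)\phi_{H'_{\sigma(i)}}(T')]\Bigr),
\]
where $\sigma$ ranges over bijections between the children of the two roots. By induction this equals $(sd)^{e(H)}\aut(H)\mathbf 1_{\{H\cong H'\}}$. Orthonormality is the case $s=1$.

For the $p$-th moment, Lemma~\ref{lem:diagram} gives at most $(pk)^{pk}$ partitions. Each has at most $pk/2$ blocks, and each block has size at most $p$. H\"older's inequality in every block yields
\[
\|\phi_H\|_p\le(pk\sqrt d)^k\prod_i\|\phi_{H_i}\|_p .
\]
Induction gives $\|\phi_H\|_p\le(pb\sqrt d)^{e(H)}$.\qed

\subsection{Proof of Proposition \ref{prop:test}}

Let $\delta_j=\P_0(\chi_j=1)$ and $\eta_j=\P_1(\chi_j=0)$.

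Under $\P_0$, condition on $X'$. If $X'=0$, the test $\chi_0$ rejects. Otherwise $\langle X,X'\rangle/\|X'\|=d^{-1/2}\sum_xg(T_x)$, where $g$ is a combination of the $f_H$ whose coefficients form a unit vector. Hence $\E g=0$, $\E g^2=1$, and $\|g\|_p\le d^{1/6}$ by \eqref{eq:family}. In the expansion of the $p$-th moment from Lemma~\ref{lem:diagram}, a block of size $2$ contributes $1$. A block of size $j\ge3$ contributes at most $d^{1-j/2+j/6}\le1$ in absolute value. The moment is thus at most $p^p$, and for large $d$,
\[
\delta_0\le p^p\theta^{-p}\le p^pd^{-6}\le d^{-5}.
\]

Under $\P_1$, the mean of $\langle X,X'\rangle$ is $\mu=ms^{N+1}$, and $\E\|X'\|^2=m$. The expectation of $X_HX'_HX_{H'}X'_{H'}$ is a sum over three pairings and one block of size four. One pairing accounts for $\mu^2$, and the other two vanish unless $H=H'$. Therefore
\[
\operatorname{Var}\langle X,X'\rangle\le2m+\frac{m^2}{d}\max_H\|f_H\|_4^4\le3m,
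\]
again by \eqref{eq:family}. The inequalities of Chebyshev and Markov give, for large $d$,
\[
\eta_0\le\P_1\{\langle X,X'\rangle\le\mu/2\}+\P_1\{\theta\|X'\|\ge\mu/2\}
\le\frac{(12+4\theta^2)m}{\mu^2}\le\frac{16}{\theta^2\rho^{2K+2}}\le\frac12 .
\]

It remains to iterate. Under $\P_0$, the expected number of ordered choices of $x_1,x_2,y_1,y_2$ is $d^4$, and their four subtrees are independent. So $\delta_{j+1}\le d^4\delta_j^2$, and
\[
d^4\delta_J\le(d^4\delta_0)^{2^J}\le d^{-2^J}\le n^{-6}.
\]
Under $\P_1$, the number of shared children that pass $\chi_j$ is $\Poi(sd(1-\eta_j))$. If $\eta_j\le1/2$, then $\eta_{j+1}\le\Pr\{\Poi(d/4)\le1\}\le e^{-d/8}\le1/2$ for large $d$. The claim follows by induction.\qed

\appendix
\section{Auxiliary results}\label{app}

\begin{lemma}[Tal \cite{Tal17}]\label{lem:tal}
There is an absolute constant $C\ge2$ with the following property. If $f$ has a circuit of size $S\ge2$ and depth $h\ge1$, and $\Lambda=(C\log S)^h$, then under the uniform measure $\|f^{\ge k}\|_2^2\le2e^{-k/\Lambda}$ for all $k\ge1$.
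\end{lemma}

\begin{lemma}[{Moment formula \cite[Chapter 12]{LP17}}]\label{lem:diagram}
Let $\Xi$ be a Poisson process with finite intensity measure $\nu$, and consider functions all of whose $\nu$-moments are finite. Define
\[
I(g_1\otimes\cdots\otimes g_k)=\sum_{Y\subset[k]}\ \prod_{i\in Y}\Bigl(-\int g_i\,d\nu\Bigr)\sum_{(x_i)_{i\notin Y}}\ \prod_{i\notin Y}g_i(x_i),
\]
where the $x_i$ range over distinct points of $\Xi$, counted with multiplicity. Then
\[
\E\prod_aI\Bigl(\bigotimes_ig_{a,i}\Bigr)=\sum_{\mathcal P}\prod_{V\in\mathcal P}\int\prod_{(a,i)\in V}g_{a,i}\,d\nu .
\]
Here $\mathcal P$ ranges over partitions of the index pairs $(a,i)$ into blocks of size at least two, in which no block contains two pairs with the same $a$.
\end{lemma}

\begin{lemma}\label{lem:facts}
The following have circuits of constant depth and size $n^{O(1)}$:
\begin{enumerate}
\item[(a)] testing whether at least $k$ of $n$ bits equal $1$, for $k=(\log n)^{O(1)}$ \cite{AB84,FKPS85};
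\item[(b)] any function with a Boolean formula of size $(\log n)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (b)]
Balance the formula to fan-in two and depth $O(\log\log n)$ \cite{Vol99}. Cut it into $O(1)$ layers of depth $\lfloor\log_2\log_2n\rfloor$. Each piece depends on at most $\log_2n$ bits, so it is an OR of at most $n$ ANDs.
\end{proof}

\end{document}
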